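# THE OKA PRINCIPLE IN BANACH SPACES WITH A SCHAUDER BASIS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A holomorphic fiber bundle $Z\to M$ obeys the *Oka principle* if the inclusion of its holomorphic sections into its continuous sections is a weak homotopy equivalence for the compact–open topology. Over finite dimensional Stein manifolds the principle goes back to Oka, and to Grauert [Gr] when the fiber is a complex Lie group. Bungart [B] allowed Banach Lie groups, Gromov [G] elliptic fibers, and Forstnerič [F] all Oka fibers. (A finite dimensional manifold $Y$ is *Oka* if holomorphic maps into $Y$, defined near a compact convex set in any $\mathbb C^n$, are uniform limits on that set of entire maps.)

Over pseudoconvex open sets in Banach spaces the linear theory is well developed [L1–2, LP, P4], but the Oka principle is known only in special cases. Line bundles are covered by the vanishing theorems. For spaces with an unconditional basis, Patyi [P1–2] derived parts of Grauert's theorem from a Runge–type hypothesis on the structure group, which he verified for solvable groups. In [P3] he proved that continuously trivial Banach vector bundles are holomorphically trivial. To our knowledge, Grauert's theorem for general groups and its extension to Oka fibers have remained open. We prove both, assuming only a Schauder basis.

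**Theorem 1.1.** *Let $M$ be a pseudoconvex open subset of a Banach space with a Schauder basis, or a holomorphic retract of such a set. Let $G$ be a complex Banach Lie group, and $P,P'\to M$ holomorphic principal $G$–bundles. The Oka principle holds for*

(a) *$Z=P\times_GY$, where $Y$ is any Oka manifold with a holomorphic action of $G$; and*

(b) *$Z=\operatorname{Iso}(P,P')$, whose sections are the isomorphisms $P\to P'$.*

*In both cases, if a continuous section is holomorphic near a holomorphically convex compact set $K\subset M$, then it can be deformed into a holomorphic section by a homotopy that moves it arbitrarily little on $K$.*

Part (a) includes maps $M\to Y$, and all bundles with compact Oka fibers, since the automorphisms of a compact complex manifold form a complex Lie group. Among the admissible $M$ are the pseudoconvex open subsets of separable spaces with the bounded approximation property, and the spaces of continuous loops in Stein manifolds. We do not treat bundles without a Banach Lie structure group, which [G, F] allow in finite dimensions.

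We use Patyi's theorem on plurisubharmonic domination [P4] and ball bundles like his, and our proof resembles his in a further respect. He avoids Runge approximation of unbounded functions by taking functions defined on the whole space and evaluating them at the points $\pi_Nx+\lambda\varrho_Nx$, obtained by rescaling the fibers of a ball bundle. Our global object is a holomorphic connection, and we use it to transport $P$ along the same rescaling. Domination provides ball bundles on which this transport is bounded, so only bounded maps have to be approximated. The outcome is that $P$ is glued together from bundles over finite dimensional bases. Sections can then be built one dimension at a time, much as Gruman and Kiselman [GK] built functions.

The same ball bundles also give the existence of holomorphic structures, and so Grauert's classification:

**Theorem 1.2.** *Let $M$ and $G$ be as in Theorem 1.1. Then:*

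(a) *Every topological principal $G$–bundle over $M$ has a holomorphic structure; and*

(b) *Holomorphic principal $G$–bundles over $M$ that are topologically isomorphic are holomorphically isomorphic.*

For instance, holomorphic vector bundles of rank $n$ over $M$ are classified by the homotopy classes of maps $M\to BU(n)$. Our reference for holomorphy in Banach spaces is [Mu].

## 2. Ball bundles

Until Section 6, $X$ is a Banach space with a Schauder basis and $\Omega\subset X$ is open and pseudoconvex. We use two results of [P4, Theorems 1.1 and 1.2]. The second rests on [LP].

**(D)** Every locally bounded function $\Omega\to\mathbb R$ is majorized by a continuous plurisubharmonic function.

**(V)** $H^1(\Omega,E)=0$ for every holomorphic Banach vector bundle $E\to\Omega$.

Over a finite dimensional Stein manifold $S$ we use the following theorems of Bungart [B]; for the last see also [Le].

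**(B1)** Every topological principal $G$–bundle has a holomorphic structure.

**(B2)** Every continuous isomorphism between holomorphic principal $G$–bundles is homotopic to a holomorphic one.

**(B3)** Holomorphic sections of a holomorphic Banach vector bundle over $S$, defined near a holomorphically convex compact set, are uniform limits on that set of global holomorphic sections.

Let $\pi_N$ be the projection on the span $X_N$ of the first $N$ basis vectors. Put $\varrho_N=\mathrm{id}-\pi_N$ and $\Omega_N=\Omega\cap X_N$. After renorming, $\|\pi_N\|\le1$ and $\|\varrho_N\|\le1$. A *gauge* is a 1–Lipschitz function $r:X\to[0,1]$ such that $\Omega=\{r>0\}$ and $-\log r$ is plurisubharmonic on $\Omega$.

**Proposition 2.1.** *Given an open cover of $\Omega$, there is a gauge $r$ such that each ball $B(x,r(x))$, $x\in\Omega$, lies in a member of the cover.*

*Proof.* Let $\delta(x)$ be the supremum of those $\varepsilon\le1$ for which $B(x,\varepsilon)$ lies in a member of the cover. By (D) there is a continuous plurisubharmonic $w\ge\log(2/\delta)$. The set
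$$\{(x,\lambda)\in\Omega\times\mathbb C:|\lambda|<e^{-w(x)}\}$$
is pseudoconvex. Let $r(x)$ be the distance from $(x,0)$ to its complement, in the maximum norm of $X\times\mathbb C$. Then $r$ is a gauge, and $r\le e^{-w}<\delta$ on $\Omega$. ∎

With a gauge we associate the following variants of the ball bundles of [L1–2]. For $N\ge1$ and $0<\alpha\le1$ let
$$
\begin{aligned}
U_N\langle\alpha\rangle&=\{x\in X:\|\varrho_Nx\|<\alpha\, r(\pi_Nx)\},\\
W_N&=\{x\in X:\|\varrho_Nx\|<r(x)/20,\ \|x\|<N,\ r(x)>1/N\},\\
K_N&=\{t\in X_{N+1}:\|\varrho_Nt\|\le r(t)/10,\ \|t\|\le N,\ r(t)\ge1/(2N)\}.
\end{aligned}
$$
These are subsets of $\Omega$. The open sets $W_N$ increase and cover $\Omega$. If $\alpha<\beta$, the closure of $U_N\langle\alpha\rangle$ in $\Omega$ lies in $U_N\langle\beta\rangle$. So there is a continuous $\chi:\Omega\to[0,1]$, equal to 1 on the first set and supported in the second. We call it a *cutoff* for this pair.

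**Proposition 2.2.** (a) *Let $x\in U_n\langle\alpha\rangle$ and $N\ge n$. Then $x-\lambda\varrho_Nx\in U_n\langle\alpha\rangle$ for $0\le\lambda\le1$. If $\alpha\le1/2$, then $x\in U_N\langle\alpha/(1-\alpha)\rangle$.*

(b) *$K_N$ is compact and holomorphically convex in $\Omega_{N+1}$, and $K_N\cup W_N\subset U_N\langle1/8\rangle$.*

(c) *If $x\in W_N$ and $t=\pi_{N+1}x$, then $t\in K_N$ and $\|\varrho_{N+1}x\|\le r(t)/10$.*

*Proof.* (a) The vector $\varrho_n(x-\lambda\varrho_Nx)$ is a convex combination of $\varrho_nx$ and $\pi_N\varrho_nx$. This gives the first claim. The second follows from $\|\varrho_Nx\|\le\|\varrho_nx\|$ and
$$r(\pi_Nx)\ge r(\pi_nx)-\|\varrho_nx\|>(1-\alpha)r(\pi_nx).$$

(b) $K_N$ is a compact sublevel set of a continuous plurisubharmonic function on $\Omega_{N+1}$, hence holomorphically convex [H, Theorem 4.3.4]. If $\|\varrho_Nx\|\le r(x)/10$, then $r(\pi_Nx)\ge9r(x)/10$, which gives the inclusion.

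(c) We have $r(t)>19r(x)/20$, while $\|\varrho_Nt\|$ and $\|\varrho_{N+1}x\|$ are at most $\|\varrho_Nx\|$. ∎

## 3. Reduction to finitely many variables

The following is the main step. Isomorphisms between fibers are always $G$–equivariant.

**Proposition 3.1.** *Let $P\to\Omega$ be a holomorphic principal $G$–bundle. There are a gauge and isomorphisms*
$$\theta_N(x):P_{\pi_Nx}\to P_x,\qquad x\in U_N\langle1/2\rangle,$$
*holomorphic in $x$, such that $\theta_N(x)=\mathrm{id}$ for $x\in\Omega_N$, and*
$$\theta_n(x)=\theta_N(x)\,\theta_n(\pi_Nx)\qquad\text{for } n\le N,\ x\in U_n\langle1/3\rangle.\tag{3.1}$$

We need some preparation. Let $\operatorname{ad}P$ be the Banach bundle whose fiber at $x$ is the Lie algebra of $\operatorname{Aut}P_x$. With a partition of unity, give it a continuous norm that is locally equivalent to the norms coming from trivializations.

Call a holomorphic map $h$ from an open set of a Banach space into $G$ *tame* if $h^{-1}dh$, $\operatorname{Ad}h$ and $\operatorname{Ad}h^{-1}$ are bounded. Products and inverses of tame maps are tame.

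Suppose $h(s,z)$, $0\le s\le1$, solves $h^{-1}\partial_sh=b$, $h(0,z)=1$, where $b$ is holomorphic in $z$, and $b$, $d_zb$ are bounded. Then $h(1,\cdot)$ is tame. Indeed, with $\eta=h^{-1}d_zh$ we have
$$\partial_s\operatorname{Ad}h=\operatorname{Ad}h\circ\operatorname{ad}b,\qquad \partial_s\eta=d_zb+[\eta,b],$$
and Gronwall's inequality applies. In particular, $\exp a$ is tame if $a$ and $da$ are bounded.

Finally, an *$N$–product* is a finite product
$$\exp a_1(t,y)\cdots\exp a_q(t,y)\in\operatorname{Aut}P_t,\qquad t\in\Omega_N,\ y\in\varrho_NX,$$
where each $a_j(t,y)\in\operatorname{ad}P_t$ is a continuous polynomial in $y$ without constant term, with coefficients holomorphic in $t\in\Omega_N$. The next lemma is a version, for nontrivial bundles, of the approximation of bounded maps in [P3, Section 3].

**Lemma 3.2.** *Let $V\subset\Omega_{N+1}$ be an open neighborhood of $K_N$. Let $g(t,y)\in\operatorname{Aut}P_t$ be holomorphic for $t\in V$, $y\in\varrho_{N+1}X$, $\|y\|<r(t)/5$. Suppose that $g(t,0)=1$, and that $g^{-1}d_yg$ is bounded whenever $t$ stays in a compact subset of $V$. Given $\varepsilon>0$, there is an $(N+1)$–product $\tilde g$ such that*
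$$\tilde gg^{-1}=\exp c,\quad\|c\|<\varepsilon,\qquad\text{for } t\in K_N,\ \|y\|\le r(t)/10.$$

*Proof.* Shrink $V$ so that $g^{-1}d_yg$ is bounded. If $q$ is large, then
$$g\big(t,\tfrac{j-1}qy\big)^{-1}g\big(t,\tfrac jqy\big),\qquad j=1,\dots,q,$$
is uniformly close to 1. It therefore equals $\exp b_j(t,y)$, with $b_j$ bounded and holomorphic and $b_j(t,0)=0$. Thus $g=\exp b_1\cdots\exp b_q$.

By Cauchy's estimates, the Taylor series of $b_j$ in $y$ converges uniformly for $t\in K_N$, $\|y\|\le r(t)/10$. Its coefficient of degree $d$ is a holomorphic section over $V$ of a Banach bundle on $\Omega_{N+1}$, namely the bundle of $d$–homogeneous polynomials $\varrho_{N+1}X\to\operatorname{ad}P_t$. Truncate the series and approximate the remaining coefficients by (B3). This gives polynomials $a_j$ as close to $b_j$ as we wish on the set in question. A product of $q$ exponentials is a tame function of its exponents on bounded sets, so $\tilde g=\exp a_1\cdots\exp a_q$ has the required property. ∎

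*Proof of Proposition 3.1.* The differences of local holomorphic connections on $P$ form a cocycle with values in $\operatorname{Hom}(X,\operatorname{ad}P)$, the Atiyah cocycle. By (V) it is a coboundary, so $P$ has a holomorphic connection. When the segment $[x,x']$ lies in $\Omega$, let $\tau(x',x):P_x\to P_{x'}$ be parallel transport along it. It is holomorphic in $(x',x)$.

Cover $\Omega$ by balls $B$ with trivializations of $P|B$ in which the connection form and its derivative are bounded. In such a trivialization $\tau$ is tame on $B\times B$, because $\tau^{-1}$ is obtained from a differential equation of the type above. Choose a gauge for this cover by Proposition 2.1.

We first construct isomorphisms
$$\varphi_N(x)=\tau(x,\pi_Nx)\,g_N(\pi_Nx,\varrho_Nx):P_{\pi_Nx}\to P_x,\qquad x\in U_N\langle1\rangle,$$
where $g_N$ is an $N$–product, that satisfy (3.1) approximately. Note that $\varphi_N=\mathrm{id}$ on $\Omega_N$. Put $g_1=1$, and suppose $g_N$ has been found.

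Let $V=U_N\langle1/8\rangle\cap X_{N+1}$. If $t\in V$, $y\in\varrho_{N+1}X$ and $\|y\|<r(t)/5$, then $r(t)\le\frac98r(\pi_Nt)$, and so
$$\|t+y-\pi_Nt\|<\big(\tfrac18+\tfrac9{40}\big)r(\pi_Nt)<\tfrac12r(\pi_Nt).\tag{3.2}$$
Hence we can define
$$g(t,y)=\tau(t+y,t)^{-1}\varphi_N(t+y)\,\varphi_N(t)^{-1}\in\operatorname{Aut}P_t,$$
and $g(t,0)=1$.

Fix $t_0\in V$. For $t$ near $t_0$ and all admissible $y$, (3.2) puts $\pi_Nt$, $t$ and $t+y$ in $B(\pi_Nt_0,r(\pi_Nt_0))$, hence in one ball of our cover. In the trivialization over that ball every factor of $g$ is tame, once $t$ is restricted to a small enough neighborhood of $t_0$. So Lemma 3.2 applies. We take $\varepsilon=2^{-N}$ and $g_{N+1}=\tilde g$. By Proposition 2.2(c), for $x\in W_N$ and $t=\pi_{N+1}x$,
$$\varphi_{N+1}(x)\varphi_N(t)=e_N(x)\varphi_N(x),\qquad e_N(x)=\tau(x,t)\exp(c)\,\tau(x,t)^{-1},\quad\|c\|<2^{-N}.\tag{3.3}$$

Now we pass to the limit. For $N\ge n$ and $x\in U_n\langle1/2\rangle$, Proposition 2.2(a) allows us to form
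$$\psi_{n,N}(x)=\varphi_N(x)\,\varphi_{N-1}(\pi_Nx)\cdots\varphi_n(\pi_{n+1}x):P_{\pi_nx}\to P_x .$$
If also $x\in W_N$, then $\psi_{n,N+1}(x)=e_N(x)\psi_{n,N}(x)$.

Fix $x_0\in U_n\langle1/2\rangle$ and a small $\delta>0$. For all large $N$, the ball $B(x_0,\delta)$ lies in $W_N$ and is mapped by $\pi_{N+1}$ into $B(x_0,2\delta)$. In a trivialization near $x_0$, (3.3) then gives $e_N=\exp c_N$ on $B(x_0,\delta)$, where $\|c_N\|\le C2^{-N}$ and $C$ is independent of $N$. Thus $\theta_n=\lim_N\psi_{n,N}$ exists locally uniformly, and is holomorphic.

If $x\in X_N$, the factors with index $\ge N$ are identities. So $\theta_n=\mathrm{id}$ on $\Omega_n$, and
$$\theta_n(\pi_Nx)=\varphi_{N-1}(\pi_Nx)\cdots\varphi_n(\pi_{n+1}x).$$
For $x\in U_n\langle1/3\rangle\subset U_N\langle1/2\rangle$ and $j\ge N$ we therefore have $\psi_{n,j}(x)=\psi_{N,j}(x)\theta_n(\pi_Nx)$. Letting $j\to\infty$ gives (3.1). ∎

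## 4. Sections

Let $G$ act holomorphically on a completely metrizable complex Banach manifold $F$, and let $Z=P\times_GF$. This space is metrizable and locally completely metrizable, so we can fix a complete metric on it.

Let $\Pi$ be the closed unit ball of $\mathbb R^k$. When $k=0$ it is a point and $\partial\Pi=\emptyset$. We consider the following property of a bundle over a manifold $S$. It does not depend on the metric.

**$(O_k)$** Let $K\subset S$ be compact and holomorphically convex, possibly empty, and let $\varepsilon>0$. Let $f_p$, $p\in\Pi$, be a continuous family of continuous sections, all holomorphic on one neighborhood of $K$, and holomorphic on $S$ for $p\in\partial\Pi$. Then the family can be deformed into a family of holomorphic sections by a homotopy that is fixed for $p\in\partial\Pi$ and stays within $\varepsilon$ of $f_p$ on $K$.

If $(O_k)$ holds for all $k$, then so does the Oka principle. We use Forstnerič's theorem [F, Theorem 5.4.4]:

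**(F)** A holomorphic fiber bundle with Oka fiber over a finite dimensional Stein manifold has $(O_k)$ for every $k$.

**Proposition 4.1.** *Fix $k\ge0$. If $Z|\Omega_N$ has $(O_k)$ for every $N$, then $Z\to\Omega$ has $(O_k)$.*

*Proof.* The $\theta_N$ of Proposition 3.1 induce biholomorphisms between fibers of $Z$, which we denote by the same letters. By (3.1),
$$\theta_N(x)\theta_N(x')^{-1}=\theta_l(x)\theta_l(x')^{-1}\quad\text{if } l\le N,\ \ x,x'\in U_l\langle1/3\rangle,\ \ \pi_Nx=\pi_Nx'.\tag{4.1}$$

Let $K$, $\varepsilon$, $f_p$ be given, with all $f_p$ holomorphic on an open set $V\supset K$. If $k>0$, collapse a thin collar of $\Pi$ onto $\partial\Pi$. This changes the family arbitrarily little on $K$. So we may assume that $f_p$ is holomorphic for $|p|\ge c_1$, for some $0<c_1<1$. Choose $c_1<c_2<\cdots\to1$ and put $\Pi_N=\{p\in\Pi:|p|\le c_N\}$.

Let $L_N$ be the holomorphic hull of $\pi_NK$ in $\Omega_N$. We claim that $L_N\subset V$ for large $N$. The sets $L_N$ lie in the closed convex hull of $K\cup\bigcup_j\pi_jK$, which is compact. For large $N$ the gauge is bounded below on them by a positive constant, because $-\log r$ is plurisubharmonic. If the claim failed, a sequence of points of $L_N\setminus V$, with $N\to\infty$, would therefore converge to some $t\in\Omega\setminus V$. But then $|h(t)|\le\max_K|h|$ for every holomorphic $h:\Omega\to\mathbb C$. This forces $t\in K$, a contradiction.

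Fix a large $m$, and put $f^{m-1}=f$. For $N=m,m+1,\dots$ we shall deform $f^{N-1}$ into a family $f^N$ such that:

1. every $f^N_p$ is holomorphic on $U_N\langle1/4\rangle$;
2. $f^N_p(x)=\theta_N(x)f^N_p(\pi_Nx)$ for $x\in U_N\langle1/4\rangle$, $p\in\Pi_N$;
3. $f^N_p=f_p$ for $|p|\ge c_{N+1}$.

Step $N$ consists of two homotopies, with parameter $0\le\lambda\le1$.

The first is a *rescaling*. Let $\chi$ be a cutoff for $U_N\langle1/3\rangle\subset U_N\langle1/2\rangle$. Let $\kappa:\Pi\to[0,1]$ be continuous, equal to 1 on $\Pi_N$ and to 0 for $|p|\ge c_{N+1}$. On $U_N\langle1/2\rangle$ replace $f^{N-1}_p(x)$ by
$$\theta_N(x)\theta_N(x')^{-1}f_p^{N-1}(x'),\qquad x'=x-\lambda\kappa(p)\chi(x)\varrho_Nx,\tag{4.2}$$
and change nothing elsewhere. For $p\in\Pi_N$ and $x\in U_N\langle1/3\rangle$ this ends at $\theta_N(x)f^{N-1}_p(\pi_Nx)$.

The second is a *correction*. Apply $(O_k)$ over $\Omega_N$ to the family $f_p^{N-1}|\Omega_N$, $p\in\Pi_N$. As the compact set use $L_m$ if $N=m$, and $K_{N-1}$ if $N>m$. In the latter case the hypotheses hold by properties 1 and 3 of $f^{N-1}$ and Proposition 2.2(b). Let $h_{p,\lambda}$ be the resulting homotopy, and let $\chi'$ be a cutoff for $U_N\langle1/4\rangle\subset U_N\langle1/3\rangle$. We continue with
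$$\theta_N(x)\,h_{p,\lambda\chi'(x)}(\pi_Nx),\qquad p\in\Pi_N,\ x\in U_N\langle1/3\rangle,\tag{4.3}$$
again changing nothing elsewhere. This is continuous because $h$ is fixed on $\partial\Pi_N$.

The resulting $f^N$ satisfies 2 and 3, and it satisfies 1 for $p\in\Pi_N$. If $p\notin\Pi_N$, then $f_p^{N-1}=f_p$ is holomorphic on $\Omega$, and (4.2) is holomorphic on $U_N\langle1/3\rangle$. So 1 holds for these $p$ as well.

We now specify the accuracy of the corrections. If $N>m$, $l<N$, $x\in W_l$ and $t=\pi_Nx$, then (4.3) equals
$$\theta_l(x)\,\theta_l(t)^{-1}h_{p,\lambda}(t).$$
By Proposition 2.2, $t$ ranges in a compact subset of $K_{N-1}\cap U_l\langle1/4\rangle$. So we can choose $h$ such that
$$\text{the correction moves }\theta_l(x)^{-1}f_p(x)\text{ by less than }2^{-N},\quad\text{for all } l<N,\ x\in W_l.\tag{4.4}$$
Here $f_p$ stands for the section being deformed. For every $N\ge m$ we also require that the correction move the sections by less than $2^{-N-1}\varepsilon$ on $K$. This is possible once $K\subset W_m$.

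Next we examine the rescalings. If $N>m$ and $p\in\Pi_{N-1}$, the rescaling in step $N$ is stationary on $U_{N-1}\langle1/4\rangle$. This follows from property 2, Proposition 2.2(a) and (4.1). It is stationary everywhere if $|p|\ge c_{N+1}$.

Given $|p|<1$, let $n=n(p)\ge m$ be the least index with $p\in\Pi_n$, and let $x\in W_l$, $l<n$. Then only the rescalings in steps $n-1$ and $n$ can affect the value at $(p,x)$, and they precede every correction that does. By (4.1), during these rescalings the value has the form
$$\theta_l(x)\theta_l(x'')^{-1}f_p(x''),\qquad\|x''-x\|\le2\|\varrho_{n-1}x\|.\tag{4.5}$$
Since $\varrho_N\to0$ uniformly on $K$, we may take $m$ so large that (4.5) is within $\varepsilon/2$ of $f_p(x)$ for all $x\in K$ and all $p$.

Run the steps on consecutive time intervals that fill $[0,1)$. On $\Pi_n\times W_l$ the late rescalings are stationary. So by (4.4), the homotopy composed with $\theta_l^{-1}$ converges there uniformly as time tends to 1. By property 1 the limit is holomorphic in $x$. This extends the homotopy continuously to time 1 for $|p|<1$.

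For $|p|=1$ the homotopy is constant. Suppose $(p,x)\to(p_0,x_0)$ with $|p|<1=|p_0|$. Then $n(p)\to\infty$ and $\varrho_{n(p)-1}x\to0$. By (4.4) and (4.5), the values at $(p,x)$ tend to $f_{p_0}(x_0)$, uniformly in time. Thus the homotopy is continuous everywhere. It is fixed on $\partial\Pi$, stays within $\varepsilon$ of $f_p$ on $K$, and ends in holomorphic sections. ∎

Together with (F), this proves Theorem 1.1(a), including the approximation, when $M=\Omega$.

## 5. Principal bundles

The bundle $\operatorname{Iso}(P,P')$ has fiber $G$ and structure group $G\times G$, so Proposition 4.1 is available for it. The following lemma reduces questions about paths to the case $k=0$.

**Lemma 5.1.** *Let $P\to S$ be a holomorphic principal $G$–bundle, and suppose that the statement (B2) is true over $S\times(\mathbb C/\mathbb Z)$. Let $g_\lambda$, $0\le\lambda\le1$, be a path of continuous automorphisms of $P$, with $g_0=1$ and $g_1$ holomorphic. Then it is homotopic, with fixed endpoints, to a path of holomorphic automorphisms.*

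*Proof.* Form two holomorphic bundles over $S\times(\mathbb C/\mathbb Z)$ from $P\times\mathbb C$, by identifying $(u,\zeta)$ with $(u,\zeta+1)$, respectively with $(g_1u,\zeta+1)$. An isomorphism from the first to the second is a family $a(\zeta)$ of automorphisms of $P$ with $a(\zeta+1)=g_1a(\zeta)$. A continuous one is determined by $a_0(\zeta)=g_{\operatorname{Re}\zeta}$ for $0\le\operatorname{Re}\zeta\le1$. Let $a_\mu$ be a homotopy from $a_0$ to a holomorphic $a_1$. The paths $\lambda\mapsto a_\mu(\lambda)a_\mu(0)^{-1}$ give the required homotopy. ∎

**Proposition 5.2.** *Over $\Omega$, the bundle $\operatorname{Iso}(P,P')$ has $(O_0)$ and obeys the Oka principle.*

*Proof.* We first recall how (B2) and (B3) imply $(O_0)$ over a finite dimensional Stein manifold $S$. Let $f$ be a continuous isomorphism, holomorphic on a Stein neighborhood $V$ of $K$. By (B2) there is a path $g_\lambda$ of continuous automorphisms of $P$ with $g_0=1$ and $fg_1^{-1}$ holomorphic. In particular $g_1$ is holomorphic on $V$.

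Apply Lemma 5.1 over $V$, and multiply the homotopy parameter by a function supported in $V$ and equal to 1 near $K$. This changes the path, but not its endpoints, so that all $g_\lambda$ become holomorphic on one neighborhood of $K$. For large $q$ write $g_{j/q}=g_{(j-1)/q}\exp b_j$ near $K$, with $b_j$ small and holomorphic. Approximate $b_j$ on $K$ by global sections $a_j$, using (B3), and put
$$\tilde g_\lambda=\exp a_1\cdots\exp a_{j-1}\exp\big((q\lambda-j+1)a_j\big),\qquad j-1\le q\lambda\le j.$$
Then $\tilde g_\lambda$ is as close to $g_\lambda$ on $K$ as we wish. The homotopy $fg_\lambda^{-1}\tilde g_\lambda$ proves $(O_0)$ over $S$. Proposition 4.1 now gives $(O_0)$ over $\Omega$.

If there is no continuous isomorphism $P\to P'$, nothing more has to be proved. Otherwise there is a holomorphic one, and we may take $P'=P$. Let $\Gamma_h\subset\Gamma_c$ be the groups of holomorphic and of continuous automorphisms of $P$. The inclusion is onto on $\pi_0$. It is one to one on $\pi_0$ by Lemma 5.1, because what we have proved also applies to the pseudoconvex set $\Omega\times\mathbb C^*\cong\Omega\times(\mathbb C/\mathbb Z)$.

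Now apply this to the Banach Lie group $C(S^k,G)$ and the bundle $P\times_GC(S^k,G)$. Its holomorphic and continuous automorphisms are the continuous maps of $S^k$ into $\Gamma_h$ and $\Gamma_c$, respectively. So $[S^k,\Gamma_h]\to[S^k,\Gamma_c]$ is bijective. For either group, $\pi_k(\Gamma)$ is the kernel of the evaluation homomorphism $[S^k,\Gamma]\to\pi_0(\Gamma)$. Hence the inclusion induces isomorphisms of all homotopy groups. ∎

**Proposition 5.3.** *Every topological principal $G$–bundle $Q\to\Omega$ has a holomorphic structure.*

*Proof.* Take any gauge. The map $\pi_N$ is a deformation retraction of $U_N\langle1\rangle$ onto $\Omega_N$. So there are continuous isomorphisms $\sigma_N(x):Q_{\pi_Nx}\to Q_x$, $x\in U_N\langle1\rangle$, equal to the identity on $\Omega_N$.

We construct holomorphic structures $P_N$ on $Q|\Omega_N$, and continuous isomorphisms $f_N:\pi_N^*P_N\to Q$ over $U_N\langle1\rangle$, such that $f_{N+1}^{-1}f_N$ is holomorphic over $U_N\langle1/4\rangle$. The holomorphic structures that the $f_N$ induce on $Q|W_N$ are then compatible, and they define one on $Q$.

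Take $P_1$ from (B1) and put $f_1=\sigma_1$. Suppose $P_N$ and $f_N$ are given. By (B1), choose a holomorphic structure $P'$ on $Q|\Omega_{N+1}$. The Hartogs domain $D=U_N\langle1\rangle\cap X_{N+1}$ is pseudoconvex. So by (B2) there is a path $g_\lambda$ of continuous automorphisms of $Q|D$ such that $g_0=1$ and $g_1f_N:\pi_N^*P_N\to P'$ is holomorphic over $D$.

Let $\chi$ be a cutoff for $U_N\langle1/2\rangle\subset U_N\langle1\rangle$. Then $a(t)=g_{\chi(t)}(t)$ extends by the identity to an automorphism of $Q|\Omega_{N+1}$. Let $P_{N+1}$ be the structure for which $a:P_{N+1}\to P'$ is holomorphic. Then
$$f_N:\pi_N^*P_N\to P_{N+1}\quad\text{is holomorphic over } U_N\langle1/2\rangle\cap X_{N+1}.\tag{5.1}$$

For $x\in U_N\langle1/2\rangle\subset U_{N+1}\langle1\rangle$ put
$$b(x)=\sigma_{N+1}(x)^{-1}f_N(x)f_N(\pi_{N+1}x)^{-1}\in\operatorname{Aut}Q_{\pi_{N+1}x}.$$
Thus $b(x)=1$ if $x\in X_{N+1}$. With a cutoff $\chi'$ for $U_N\langle1/4\rangle\subset U_N\langle1/2\rangle$, define
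$$f_{N+1}(x)=\sigma_{N+1}(x)\,b\big(\pi_{N+1}x+\chi'(x)\varrho_{N+1}x\big)$$
on $U_N\langle1/2\rangle$, and $f_{N+1}=\sigma_{N+1}$ on the rest of $U_{N+1}\langle1\rangle$. This is continuous. On $U_N\langle1/4\rangle$ we get $f_{N+1}(x)^{-1}f_N(x)=f_N(\pi_{N+1}x)$, which is holomorphic by (5.1). ∎

## 6. Retracts

Theorems 1.1 and 1.2 are now proved for $M=\Omega$. In general, let $i:M\to\Omega$ and $R:\Omega\to M$ be holomorphic, with $R\circ i=\mathrm{id}$. Pull back the bundles and sections by $R$, apply the results over $\Omega$, and then pull back by $i$. This proves Theorem 1.2. It also exhibits the inclusion of spaces of sections over $M$ as a retract of the one over $\Omega$, and a retract of a weak homotopy equivalence is again one.

For the approximation, note that $i(M)$ is the zero set of the holomorphic map $x\mapsto x-iR(x)$. So $i(K)$ is holomorphically convex in $\Omega$ whenever $K$ is holomorphically convex in $M$, and the same pullback argument applies. This completes the proof of Theorem 1.1.

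It remains to justify the examples in the Introduction. If $X$ is separable with the bounded approximation property, then $X\oplus X'$ has a Schauder basis for some $X'$ [Pe]. Any pseudoconvex $\Omega\subset X$ is a retract of $\Omega\times X'$. A Stein manifold $S$ is a holomorphic retract of a pseudoconvex open set $D\subset\mathbb C^n$, by the theorem of Docquier and Grauert (see [F]). Hence its loop space $C(S^1,S)$ is a retract of $C(S^1,D)$, which is a pseudoconvex open subset of $C(S^1,\mathbb C^n)$, a space with a Schauder basis.
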